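\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bd}{\mathbf d}
\newcommand{\bb}{\mathbf b}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\hf}{\tfrac12}
\newcommand{\tu}{\tilde u}
\newcommand{\trho}{\tilde\rho}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname*{Res}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{A secondary term in the sixth moment of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

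\begin{abstract}
Conrey, Iwaniec and Soundararajan evaluated the sixth moment of Dirichlet $L$-functions, averaged over the primitive characters of conductor about $Q$ and over a short piece of the critical line, with an error $O(Q^{19/10+\eps})$. The moment conjectures predict the error $O(Q^{3/2+\eps})$ and leave its true size open.

We determine this error asymptotically when the moduli carry the large sieve weight $q/\varphi(q)$. It equals an explicit constant times $Q^{3/2}$, up to $O(Q^{10/7+\eps})$, and the constant is positive for nonnegative test functions. Thus the conjectured exponent holds and is best possible. The proof is unconditional. It turns the passage to the complementary divisor into an exact functional equation of a multiple Dirichlet series, and the new term corresponds to the highest root of $E_6$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The setup}
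Fix $\kappa\in\{0,1\}$. We write $\sum^*$ for a sum over primitive Dirichlet characters, and $\sum^\kappa$ for a sum over those with $\chi(-1)=(-1)^\kappa$. Let $\Psi$ be a smooth compactly supported function on $(0,\infty)$, and put $\widetilde\Psi(z)=\int_0^\infty\Psi(x)x^{z-1}dx$.

Let $h(t)$ be holomorphic in the strip $|\Im t|<4$ and decay there faster than any power of $|t|$. If $\kappa=0$, we also require $h$ to vanish to order at least $3$ at $t=\pm i/2$. For instance, $(t^2+\frac14)^3e^{-t^2}$ is allowed for both parities, and $e^{-t^2}$ is allowed for $\kappa=1$. We shall study
\[
M(Q)=\sum_q\Psi\Big(\frac qQ\Big)\frac q{\varphi(q)}
\sideset{}{^\kappa}\sum_{\chi\bmod q}\int_\RR|L(\hf+it,\chi)|^6h(t)\,dt .
\]
The factor $q/\varphi(q)$ is the weight with which primitive characters enter the large sieve inequality.

\subsection{The error term in the sixth moment}
Huxley \cite{Hu} bounded the sixth moment of this family by $O(Q^2\log^9Q)$. Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} conjectured an asymptotic formula for each modulus, with error $O(q^{1/2+\eps})$ (cf.\ Conjecture 2 of \cite{CIS}). After summation over $q$ it predicts
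\[
M(Q)=Q^2P(\log Q)+O(Q^{3/2+\eps})
\]
for a certain polynomial $P$. Conrey, Iwaniec and Soundararajan \cite{CIS} obtained the conjectured main term with error $O(Q^{19/10+\eps})$. Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR} removed the integral over $t$, with error $O(Q^{2-11/1196+\eps})$. Both papers use the weight $1$ in place of $q/\varphi(q)$.

Two questions remain. The first is whether the exponent $3/2$ can be reached. The second is whether the errors for different moduli cancel: the family has about $Q^2$ members, so square root cancellation would leave only $O(Q^{1+\eps})$.

For quadratic characters square root cancellation fails at the third moment. Diaconu, Goldfeld and Hoffstein \cite{DGH} predicted a term of size $X^{3/4}$ there. It was established by Diaconu \cite{D} over rational function fields and by Diaconu and Whitehead \cite{DW} over $\QQ$. These works use a multiple Dirichlet series with an extra functional equation coming from quadratic reciprocity. A multiple Dirichlet series for the family of all characters was introduced by Baluyot and \v Cech \cite{BC}. They recover the main terms of \cite{CFKRS} from its conjectural continuation slightly beyond the first poles.

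\subsection{The main theorem}
We answer both questions for $M(Q)$. Let $\Gamma_\RR(z)=\pi^{-z/2}\Gamma(z/2)$. For $e\in\{0,1\}$ set
\[
b_e(y)=\left|\frac{\Gamma_\RR(\frac14+e+iy)}{\Gamma_\RR(\frac34+e+iy)}\right|^2,\qquad
J_\kappa(t)=\sum_{e=0,1}\int_\RR b_{e+\kappa}(y-t)\,b_e(y)^3\,dy,
\]
where $e+\kappa$ is reduced modulo $2$. The integral converges since $b_e(y)\asymp(1+|y|)^{-1/2}$. Set also
\begin{equation}\label{E:Cr}
\begin{split}
\mathcal C(r)={}&(1-r)^6(1+6r+20r^2+30r^3+20r^4+6r^5+r^6)\\
&+r^2(1-r)^{10}(1+10r+19r^2-20r^4-20r^5-21r^6-10r^7-r^8).
\end{split}
\end{equation}
We have $\mathcal C(r)=1-20r^3+O(r^4)$, and we shall see that $\mathcal C(p^{-1/2})>0$ for every prime $p$.

\begin{Thm}\label{T:main}
For every $\eps>0$,
\[
M(Q)=Q^2P(\log Q)+C\,\widetilde\Psi(\tfrac32)\,Q^{3/2}+O_{\Psi,h,\eps}(Q^{10/7+\eps}).
\]
Here $P$ is the polynomial of degree at most $9$ predicted by \cite{CFKRS}, and
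\[
C=\frac{\zeta(\hf)^{10}}{16\pi}\prod_p\mathcal C(p^{-1/2})\int_\RR h(t)J_\kappa(t)\,dt .
\]
In particular, if $\Psi$ and $h|_\RR$ are nonnegative and not identically zero, then the coefficient of $Q^{3/2}$ is positive.
\end{Thm}

Both the weight $q/\varphi(q)$ and the integral over $t$ are needed in our argument. We make no claim about a secondary term for the weight $1$, or at the central point alone.

\subsection{The idea of the proof}
The general plan is that of \cite{DGH} and \cite{DW}. One inserts correction factors into a multiple Dirichlet series to gain a functional equation, continues the series by Bochner's theorem, and removes the corrections by a sieve.

In place of quadratic reciprocity we use the device of \cite{CIS}: a divisor of $m\pm n$ is exchanged for the complementary divisor. The main new ingredient is a system of correction factors for which this exchange and the functional equation of the $L$-functions are both exact. The corrected sixth moment then equals its diagonal part plus a dual sixth moment of the same kind. We apply the functional equation to all six $L$-functions of the dual moment. The diagonal of the resulting series produces the term $Q^{3/2}$.

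\subsection{Organization of the paper}
In Section~\ref{S:local} we construct the correction factors at one prime. In Section~\ref{S:series} we define the global series and treat the real place. Section~\ref{S:cont} gives the continuation, with bounds uniform in a twist. In Section~\ref{S:proof} we carry out the sieve and compute $C$. In Section~\ref{S:CFKRS} we identify $P$ and explain the relation to $E_6$.

\section{Local data and two involutions}\label{S:local}

\subsection{Parameters}
Fix purely imaginary shifts $\mu=(\mu_1,\dots,\mu_6)$ with $|\mu_j|\le1/100$. They are needed only in Section~\ref{S:CFKRS}, and all estimates will be uniform in them. For $s,\gamma\in\CC$ and $j=1,2,3$ put
\[
\alpha_j=s+\mu_j,\quad\beta_j=s-\mu_{j+3},\quad\sigma=(\alpha,\beta,\gamma),\quad
w=\gamma+\hf\sum_j(\alpha_j+\beta_j).
\]
We use $(s,w)$ as coordinates. Define two involutions
\[
\sigma^*=(-\beta,-\alpha,2w-\gamma),\qquad
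\sigma'=(\alpha+\tfrac\gamma2,\beta+\tfrac\gamma2,-\gamma),
\]
and put $\sigma''=(\sigma')^*$. The first involution sends $(s,w)$ to $(-s,w)$ and exchanges the two halves of $\mu$. The second preserves $\mu$. Quantities attached to $\sigma'$ and $\sigma''$ carry primes; thus $2w'=2w-\gamma$ and $\gamma''=2w$.

\emph{In inequalities, in descriptions of regions, and in the exponents of estimates, $s,\gamma,w$ and their primed versions stand for their real parts.} The real parts satisfy
\[
\gamma'=-\gamma=3s-w,\qquad s'=-s''=\frac{w-s}2 .
\]
Throughout, $\eta>0$ is small and fixed, and implied constants may depend on it. The constant in an exponent $O(\eta)$ is absolute.

\subsection{Data}
Fix a prime $p$ and put
\[
r=p^{-1/2},\quad u_j=p^{-\alpha_j},\quad\tu_j=p^{-\beta_j},\quad v=p^{-\gamma},\quad
\zeta_p(z)=(1-p^{-z})^{-1},
\]
\[
L_\sigma(z)=\prod_{j=1}^3(1-ru_jz)^{-1}(1-r\tu_jz^{-1})^{-1}.
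\]
A \emph{datum} is a pair $\bd=(R,F)$, where $F\in\CC$ and $R$ is a linear combination of the monomials $z^k$, $|k|\le3$. Let $\|\bd\|$ be the sum of the absolute values of $F$ and of the coefficients of $R$.

Suppose $s>-1/2$. Let $c(k)$ be the coefficient of $z^k$ in the Laurent expansion of $L_\sigma R$ on $|z|=1$, and put
\[
g=c(0)-\frac{Fv}{p-1},\qquad \Delta(\bd,\sigma)=g(1-v)+Fv(1-v/p).
\]
For $x\in\QQ_p\setminus\{0,1\}$ let $k=\ord x$ and $l=\max(0,\ord(1-x))$. Define
\begin{equation}\label{E:f}
f_{\bd,\sigma}(x)=\begin{cases}c(k),&k\ne0,\\
g+F(1-v/p)(v+v^2+\dots+v^l),&k=0.\end{cases}
\end{equation}
If $v\ne p$, this function determines $\bd$. For $\gamma>0$, orthogonality of characters gives
\begin{equation}\label{E:orth}
f_{\bd,\sigma}(x)=c(k)+\mathbf 1_{k=0}\,F\sum_{n\ge1}\frac{v^n}{\varphi(p^n)}
\sideset{}{^*}\sum_{\chi\bmod p^n}\chi(x).
\end{equation}
Indeed, the inner sum is $\varphi(p^n)\mathbf 1_{l\ge n}-\varphi(p^{n-1})\mathbf 1_{l\ge n-1}$. At $x=1$ the right side of \eqref{E:orth} equals $\zeta_p(\gamma)\Delta(\bd,\sigma)$.

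The following lemma is the local form of the passage to the complementary divisor.

\begin{Lem}\label{L:switch}
Let $s>-1/2$ and $\gamma<1$. Put $F'=\Delta(\bd,\sigma)/(1-v^{-1}p^{-1})$ and
\begin{equation}\label{E:Rprime}
R'(z)=L_{\sigma'}(z)^{-1}\Big(\sum_{k\ne0}c(k)v^{|k|/2}z^k+g+\frac{F'v^{-1}}{p-1}\Big),
\end{equation}
the product of a Laurent polynomial and a formal series. Then $\bd'=(R',F')$ is a datum, linear in $\bd$ and holomorphic in $\sigma$. If $s'>-1/2$, then
\begin{equation}\label{E:switch}
f_{\bd',\sigma'}(x)=|x|_p^{\gamma/2}|1-x|_p^{-\gamma}f_{\bd,\sigma}(x)=v^{|k|/2-l}f_{\bd,\sigma}(x).
\end{equation}
\end{Lem}

\begin{proof}
The series $\prod_j(1-ru_jz)\sum_kc(k)z^k$ contains no power $z^k$ with $k>3$. Hence neither does the product of $\prod_j(1-rv^{1/2}u_jz)$ with the bracket in \eqref{E:Rprime}, and neither does $R'$. The powers with $k<-3$ are treated in the same way.

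If $s'>-1/2$, the bracket converges on $|z|=1$. So $c'(k)=v^{|k|/2}c(k)$ for $k\neq0$, and $g'=g$. For $k=0$, the assertion \eqref{E:switch} is the identity
\[
g+\Delta(\bd,\sigma)(v^{-1}+\dots+v^{-l})=v^{-l}\big(g+F(1-v/p)(v+\dots+v^l)\big).\qedhere
\]
\end{proof}

\subsection{The basic datum}
We now construct a datum compatible with both involutions. For $n\ge0$ put
\[
K_n(a,b)=(1-\rho a)(1-\trho b)\sum_{j=0}^{n+1}(ab)^j+(1-\rho\trho)(ab)^{n+2},
\]
\[
T_n(\rho,\trho)=\frac{\det\big(K_n(u_i,\tu_j)\big)_{1\le i,j\le3}}
{\prod_{i<j}(u_i-u_j)(\tu_i-\tu_j)} .
\]
Then $T_n$ is a polynomial in all the variables, of degree at most $3$ in each of $\rho,\trho$. These objects are classical. The function $K_n$ is a Christoffel--Darboux kernel for a Bernstein--Szeg\H o weight, and $T_n(0,0)$ is the shifted sixth moment of the characteristic polynomial on $U(n)$ (cf.\ \cite{BG}). We shall verify directly what we need.

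Let $\delta=w-3|s|$ (real parts), and assume $\delta>-1$, $w>-1/2$. The \emph{basic datum} $\bb(\sigma)=(R^\bb,F^\bb)$ is given by
\[
R^\bb(z)=\frac{\zeta_p(1+2w)}{1-1/p}\sum_{n\ge0}\Big(\frac vp\Big)^nT_n(rz,r/z),\qquad
F^\bb=\zeta_p(1+2w)\sum_{n\ge0}\Big(\frac vp\Big)^nT_n(0,0).
\]
We write $S_\lambda$ for the Schur polynomial in three variables and $\lambda+k$ for $(\lambda_1+k,\lambda_2,\lambda_3)$. Let $k^\pm=\max(\pm k,0)$.

\begin{Prop}\label{P:basic}
The series above converge, and the following hold.
\begin{enumerate}
\item $\bb(\sigma^*)=\bb(\sigma)$.
\item If $\delta>0$, $\theta\ge0$ and $|z|^{\pm1}\le p^{1/2+|s|+\theta}$, then
\[
F^\bb=1+O(p^{-1-\delta}),\qquad R^\bb(z)=1+O(p^{-1-\delta+3\theta}).
\]
If $s=0$ and $w>0$, the coefficient of $z^k$ in $R^\bb-F^\bb$ is $O(p^{-1-w-|k|/2})$ for $k\ne0$, and $O(p^{-2-w})$ for $k=0$.
\item If $s>-1/2$, then $f_{\bb(\sigma),\sigma}(x)$ equals
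\begin{equation}\label{E:basic}
\zeta_p(1+2w)\zeta_p(1+2w')\,r^{|k|}\sum_{\lambda_3=0}p^{-\lambda_1}
S_{\lambda+k^+}(u)S_{\lambda+k^-}(\tu)\sum_{n=\lambda_2}^{\lambda_1+l}v^n .
\end{equation}
\end{enumerate}
\end{Prop}

\begin{proof}
Put $U=\prod_ju_j\tu_j$. From
\[
(1-ab)K_n(a,b)=(1-\rho a)(1-\trho b)-(ab)^{n+2}(a-\trho)(b-\rho)
\]
we get $K_n(b^{-1},a^{-1})=(ab)^{-n-2}K_n(a,b)$. So the passage to $\sigma^*$ multiplies $T_n$ by $U^{-n}$. It multiplies $v$ by $U$, and (1) holds term by term.

For convergence and for (2) we may therefore assume $s\ge0$, so that $\delta=\gamma$. By the Cauchy--Binet formula, $T_n$ is a sum of $O((n+1)^3)$ terms
\[
\pm\rho^a\trho^{\,b}(1-\rho\trho)^eS_\nu(u)S_{\tilde\nu}(\tu),
\]
where $0\le a,b\le3$, $e\in\{0,1\}$, $\nu_1,\tilde\nu_1\le n$, $|\nu|\ge a$ and $|\tilde\nu|\ge b$. Moreover, $T_0=1-\rho\trho$ and $|S_\nu(u)|\le(n+1)^3p^{-s|\nu|}$. This gives convergence and the first two estimates. It also gives the last two, since the terms $n=0$ cancel in $R^\bb-F^\bb$, and $\rho=rz$, $\trho=r/z$.

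To prove (3), divide the $i$-th row of the determinant by $1-\rho u_i$ and the $j$-th column by $1-\trho\tu_j$. Expanding the geometric series and applying Cauchy--Binet again, we get
\begin{multline*}
\frac{T_n(\rho,\trho)}{\prod_j(1-\rho u_j)(1-\trho\tu_j)}
=\sum_{\lambda_1\le n-1}S_\lambda(u)S_\lambda(\tu)\\
+(1-\rho\trho)\sum_{n\ge\lambda_2\ge\lambda_3\geq 0}\ \sum_{a,b\ge n}\rho^{a-n}\trho^{\,b-n}
S_{(a,\lambda_2,\lambda_3)}(u)S_{(b,\lambda_2,\lambda_3)}(\tu).
\end{multline*}
In particular, $T_n(0,0)=\sum_{\lambda_1\le n}S_\lambda(u)S_\lambda(\tu)$, whence
\[
F^\bb(1-v/p)=\zeta_p(1+2w)\sum_\lambda(v/p)^{\lambda_1}S_\lambda(u)S_\lambda(\tu).
\]
Now take $\rho=rz$, $\trho=r/z$ and sum over $n$. The first sum contributes the constant $F^\bb v/(p-1)$ to $L_\sigma R^\bb$, which is exactly what is subtracted in $g$. In the second sum put $\lambda_1=\min(a,b)$ and $k=a-b$. Then \eqref{E:f} becomes
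\[
\zeta_p(1+2w)\,r^{|k|}\sum_\lambda p^{-\lambda_1}
S_{\lambda+k^+}(u)S_{\lambda+k^-}(\tu)\sum_{n=\lambda_2}^{\lambda_1+l}v^n,
\]
and this converges absolutely under our assumptions. Adding $(1,1,1)$ to $\lambda$ multiplies the summand by $Uv/p=p^{-1-2w'}$. Summation over $\lambda_3$ gives \eqref{E:basic}.
\end{proof}

\subsection{The second symmetry}\label{SS:second}
The series \eqref{E:basic} also converges whenever $s,s'\ge0$. For such parameters we take it as the definition of the \emph{basic function}, even if $\gamma\le-1$.

Replacing $\sigma$ by $\sigma'$ exchanges the two factors $\zeta_p$. It multiplies the product of the Schur polynomials by $v^{\lambda_1+\lambda_2+|k|/2}$, and the sum over $n$ by $v^{-\lambda_1-\lambda_2-l}$. Hence \emph{the basic functions at $\sigma$ and $\sigma'$ are related by \eqref{E:switch}}. In particular,
\begin{equation}\label{E:selfdual}
\bb(\sigma)'=\bb(\sigma')\qquad\text{if }s,s'\ge0,\ -1<\gamma<1 .
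\end{equation}

For $\gamma>0$, letting $l\to\infty$ in \eqref{E:basic} gives
\begin{equation}\label{E:Delta}
\Delta(\bb(\sigma),\sigma)=\zeta_p(1+2w)\zeta_p(1+2w')
\sum_{\lambda_3=0}p^{-\lambda_1}v^{\lambda_2}S_\lambda(u)S_\lambda(\tu).
\end{equation}
The right side is holomorphic for $s>0$, $w>0$, and its product over $p$ converges absolutely there. In that region we use it as the definition of the left side.

If $v=1/p$, then $\zeta_p(1+2w)=(1-U/p^3)^{-1}$, and this factor restores the partitions with $\lambda_3>0$. Cauchy's identity then gives, for $s>-1/3$,
\begin{equation}\label{E:Cauchy}
\Delta(\bb(\sigma),\sigma)=\zeta_p\Big(2+\sum_j(\alpha_j+\beta_j)\Big)
\prod_{i,j}\zeta_p(1+\alpha_i+\beta_j)\qquad(v=1/p).
\end{equation}

\subsection{Elementary data}
We call the data $(z^k,0)$, $|k|\le3$, and $(1,1)$ \emph{elementary}. We assign to them the exponents
\[
m(z^k,0)=|k|\quad(k\ne0),\qquad m(1,0)=2,\qquad m(1,1)=4 .
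\]

\begin{Lem}\label{L:elem}
Let $\bd$ be elementary of exponent $m$. Let $s\ge0$, $\gamma\le0$ and $s'\ge-1/2-\eta$. Then $\Delta(\bd,\sigma)$ and $F'$ are $\ll p^{m\gamma'/2+O(\eta)}$, and the coefficient of $z^n$ in $R'$ is
\[
\ll p^{m\gamma'/2+O(\eta)}\,p^{-(1/2+s')\max(0,|n|-m)} .
\]
\end{Lem}

\begin{proof}
We have $|v|=p^{\gamma'}\ge1$, so $F'\ll|\Delta(\bd,\sigma)|$. Put $Y=p^{-1/2-s'}\le p^\eta$ (real parts). Only the $c(n)$ with $|n|\le6$ enter $R'$.

For $\bd=(z^k,0)$ we have $c(n)\ll(Y|v|^{-1/2})^{|n-k|}$. Hence
\[
c(n)v^{|n|/2}\ll Y^{|n-k|}|v|^{|k|/2},\qquad\Delta(\bd,\sigma)\ll Y^{|k|}|v|^{1-|k|/2}.
\]
For $\bd=(1,1)$ we have $c(n)v^{|n|/2}\ll Y^{|n|}$, $g\ll|v|$ and $\Delta(\bd,\sigma)\ll|v|^2$. So in every case the relevant coefficients of the bracket in \eqref{E:Rprime} satisfy the asserted bound. Multiplication by $L_{\sigma'}^{-1}$ preserves this bound, because its $n$-th coefficient is $O(Y^{|n|})$.
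\end{proof}

\section{The multiple Dirichlet series}\label{S:series}

\subsection{Definition}
We write $X\prec Y$ if $|X|\ll(1+|\Im s|+|\Im w|)^AY$ when the real parts stay in a compact subset of the region under discussion. Here $A$ and the implied constant may depend on that compact set, but not on the sets of primes or the data introduced below. A function has \emph{polynomial growth} if it is $\prec Y$ for a constant $Y$, which may depend on the data.

A \emph{system} is a collection of data $\bd=(\bd_p)_p$, $\bd_p=(R_p,F_p)$, with $\bd_p=\bb_p(\sigma)$ outside a finite set $S$ of primes. Put $\|\bd\|=\prod_{p\in S}p^\eta\|\bd_p\|$. A \emph{weight} is a pair $H=(H_0,H_1)$ of functions on $\RR$. We write $H_\chi=H_e$ if $\chi(-1)=(-1)^e$. Let
\[
\cL_\sigma(t,\chi)=\prod_{j=1}^3L(\hf+\alpha_j+it,\chi)L(\hf+\beta_j-it,\bar\chi),
\]
\[
Z(\sigma,\bd,H)=\sum_{q\ge1}\frac{q^{-\gamma}}{\varphi(q)}\sideset{}{^*}\sum_{\chi\bmod q}
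\int_\RR H_\chi(t)\cL_\sigma(t,\chi)\prod_{p\nmid q}R_p(\chi(p)p^{-it})\prod_{p\mid q}F_p\ dt .
\]
Denote the term $q=1$ by $Z_1$ and the remaining sum by $Z_{>1}$. To an integrable weight we attach the function
\begin{equation}\label{E:finf}
f_\infty(x)=\frac12\sum_{e=0,1}\sgn(x)^e\int_\RR H_e(t)|x|^{-it}dt,\qquad x\in\RR^\times .
\end{equation}

\begin{Lem}\label{L:conv}
Suppose $H_e(t)\prec(1+|t|)^{-1-\gamma}$. Then $Z_{>1}$ converges absolutely and is $\prec\|\bd\|$ for $s\ge0$, $\gamma>1$. The same holds for $Z_1$ if $0\le s<1/2$, $\gamma>1/2$, and also if $s>1/2$, $\gamma>0$.
\end{Lem}

\begin{proof}
By Proposition~\ref{P:basic}(2), the product of the correction factors is $O(\|\bd\|)$. For $X,T\ge1$, and uniformly for $x\ge1/2$, we have the standard estimate
\[
\sum_{1<q\le X}\ \sideset{}{^*}\sum_{\chi\bmod q}\int_{-T}^T|L(x+it,\chi)|^6dt\ll(XT)^{2+\eps}.
\]
For $x=1/2$ it follows from the approximate functional equation for $L^3$, of length $(XT)^{3/2+\eps}$, and Gallagher's hybrid large sieve \cite{G}
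\[
\sum_{q\le X}\ \sideset{}{^*}\sum_{\chi\bmod q}\int_{-T}^T\Big|\sum_na_n\chi(n)n^{it}\Big|^2dt
\ll\sum_n(X^2T+n)|a_n|^2 .
\]
For $x>1/2$ it follows by convexity of mean values. By H\"older's inequality, the range $q\asymp X$, $1+|t|\asymp T$ therefore contributes $\prec\|\bd\|(XT)^{1-\gamma+\eps}$. This is summable over dyadic $X,T$.

For $Z_1$ with $s<1/2$ use $\int_{-T}^T|\zeta(x+it)|^6dt\ll T^{3/2}$, valid locally uniformly for $1/2\le x<1$ by the fourth moment and Weyl's bound. For $s>1/2$ the zeta values are bounded.
\end{proof}

\begin{Lem}\label{L:open}
Let $H$ be integrable, and write $f_p=f_{\bd_p,\sigma}$. For $s>1/2$, $\gamma>1$ we have $Z=D+\cO$, where
\[
D=f_\infty(1)\,\zeta(\gamma)\prod_p\Delta(\bd_p,\sigma),\qquad
\cO=\sum_{x\in\QQ\setminus\{0,1\}}f_\infty(x)\prod_pf_p(x).
\]
For any bounded function $f_\infty$, the series $\cO$ converges absolutely for $s>1/2$, $\gamma\ge0$, and is $\prec\|\bd\|\sup|f_\infty|$.
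\end{Lem}

\begin{proof}
The Euler factor of the integrand at $p\nmid q$ is $(L_\sigma R_p)(\chi(p)p^{-it})$. Expand the Euler product as a sum over positive rationals $x$ prime to $q$, and use
\[
\chi(x)\int_\RR H_\chi(t)x^{-it}dt=\chi(x)f_\infty(x)+\chi(-x)f_\infty(-x).
\]
All sums converge absolutely. For fixed $x\in\QQ^\times$ the sum over $q$ and $\chi$ factors into the local sums \eqref{E:orth}. The term $x=1$ is $D$.

Now let $s>1/2$, $\gamma\ge0$. For $p\notin S$, formula \eqref{E:basic} gives $f_p(x)=1+O(p^{-2})$ if $k=l=0$, and in general
\[
f_p(x)\ll(1+l)(1+|k|)^2p^{-|k|(1/2+s)}.
\]
For $p\in S$ the last bound holds with an extra factor $\|\bd_p\|$, and with $\max(0,|k|-3)$ in place of $|k|$ in the exponent. Write $x=\pm a/b$ in lowest terms. The factors $1+l$ and the implied constants at the primes dividing $ab(a\mp b)$ multiply to $O((ab)^\eps)$. Summing over $a,b$ gives the assertion.
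\end{proof}

\subsection{The real place}
Put $G_0(z)=z(1-z)\Gamma_\RR(z)$, $G_1(z)=\Gamma_\RR(z+1)$ and $G=G_\kappa$. This function is holomorphic for $\Re z>-1$. For primitive $\chi$ of parity $\kappa$, the function
\[
\xi(z,\chi)=q^{(z-1/2)/2}G(z)L(z,\chi)
\]
is entire, also when $q=1$. It satisfies $\xi(z,\chi)=\epsilon_\chi\xi(1-z,\bar\chi)$, with $\epsilon_\chi\epsilon_{\bar\chi}=1$.

From now on $H$ denotes the weight with $H_{1-\kappa}=0$ and
\[
H_\kappa(t)=h(t)\prod_{j=1}^3\frac{G(\hf+\alpha_j+it)G(\hf+\beta_j-it)}{G(\hf+it)G(\hf-it)} .
\]
Then
\begin{equation}\label{E:xi}
q^{-\gamma}H_\kappa(t)\cL_\sigma(t,\chi)=q^{-w}h(t)\prod_{j=1}^3
\frac{\xi(\hf+\alpha_j+it,\chi)\,\xi(\hf+\beta_j-it,\bar\chi)}{G(\hf+it)G(\hf-it)}
\end{equation}
is entire in $(s,w)$ and invariant under $\sigma\mapsto\sigma^*$.

Let $-1<s<2$. By the assumptions on $h$ and Stirling's formula, $H_\kappa$ is holomorphic in $|\Im t|<3/2+s$, and is $\prec(1+|t|)^{-B}$ on closed substrips for every $B$. The vanishing of $h$ at $\pm i/2$ is used here. Let $f_\infty$ be given by \eqref{E:finf}. For $\gamma<1$ and $s'>-1$ put
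\[
f'_\infty(x)=|x|^{\gamma/2}|1-x|^{-\gamma}f_\infty(x),\qquad
H'_e(t)=\frac1{2\pi}\int_{\RR^\times}f'_\infty(x)\sgn(x)^e|x|^{it}\frac{dx}{|x|}.
\]
If also $s'<1/2$, put $X_e(z)=\Gamma_\RR(1-z+e)/\Gamma_\RR(z+e)$ and
\[
H''_e(t)=H'_e(t)\prod_{j=1}^3X_e(\hf+\alpha'_j+it)X_e(\hf+\beta'_j-it).
\]
The functional equation of the $L$-functions gives
\begin{equation}\label{E:FE}
q^{-\gamma'}H'_\chi(t)\cL_{\sigma'}(t,\chi)=q^{-\gamma''}H''_\chi(t)\cL_{\sigma''}(t,\chi).
\end{equation}

\begin{Lem}\label{L:real}
\begin{enumerate}
\item $H'_e$ is holomorphic in $\sigma$ and in $t$ for $|\Im t|<3/2+s'$, and is $\prec(1+|t|)^{-1-\gamma'}$ on closed substrips.
\item For real $t$, $H''_e(t)$ is holomorphic in $\sigma$ and is $\prec(1+|t|)^{-1-\gamma''}$.
\item If $\gamma\le0$, then $f'_\infty\prec1$. If $\gamma<0$, then $f'_\infty$ is the function attached to $H'$ by \eqref{E:finf}, and $f'_\infty(1)=0$.
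\end{enumerate}
\end{Lem}

\begin{proof}
Moving the contour in \eqref{E:finf} gives
\[
(x\partial_x)^nf_\infty(x)\prec\min(|x|,|x|^{-1})^c\qquad(n\ge0,\ c<3/2+s).
\]
Away from $x=1$, the function $f'_\infty$ satisfies the same bounds with $c<3/2+s'$. This part contributes a rapidly decreasing function to $H'_e$.

Near $x=1$ the $n$-th derivative of $f'_\infty$ is $\prec|1-x|^{\gamma'-n}$. Take a smooth dyadic partition of unity. By partial integration, the part $|1-x|\asymp y$ contributes $\prec y^{1+\gamma'}(1+y|t|)^{-B}$. Since $\gamma'>-1$, summation over $y$ gives (1).

By Stirling's formula the product of the $X_e$ is $\prec(1+|t|)^{-6s'}$, and $\gamma'+6s'=\gamma''$ on real parts. This gives (2). Part (3) follows from the bounds above and Mellin inversion.
\end{proof}

For $w>0$ we denote by $f''_\infty$ the function attached to $H''$ by \eqref{E:finf}.

\section{Meromorphic continuation}\label{S:cont}

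\subsection{Twists}
A \emph{twist} $\tau$ consists of a finite set $S$ of primes and an elementary datum $\bd_p$ for each $p\in S$. It defines a system $\bd$. Put
\[
N=\prod_{p\in S}p^{m(\bd_p)},\qquad Z_\tau(s,w)=Z(\sigma,\bd,H).
\]
Let $\bd'$ be the system for $\sigma'$ which consists of the $\bd'_p$ for $p\in S$ and of the $\bb_p(\sigma')$ for $p\notin S$. By Proposition~\ref{P:basic}(1) it is also a system for $\sigma''$. Put $Z'=Z(\sigma',\bd',H')$. In the range of Lemma~\ref{L:elem} we have
\begin{equation}\label{E:norm}
\|\bd'\|\ll N^{\gamma'/2+O(\eta)}.
\end{equation}

All regions below are intersected with $\{|s|<2,\ w<10\}$, and we identify a region of real parts with the tube over it. Let
\begin{gather*}
\Omega_0=\{w>1+3|s|\},\qquad\Omega_1=\{s>\hf,\ w-s>1\},\\
\Omega_2=\{3s-w>1,\ w+s>1,\ s-w<\hf\}.
\end{gather*}
Note that $w>1/4$ and $s'>-1/4$ on $\Omega_2$. Let $\Omega_j^*$ be the image of $\Omega_j$ under $s\mapsto-s$, and let $\Omega$ be the convex hull of all these regions. It contains the points $(0,w)$ with $1/4<w<10$.

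Let $\nu=(\alpha_1,\alpha_2,\alpha_3,-\beta_1,-\beta_2,-\beta_3)$. For a subset $I\subset\{1,\dots,6\}$ with three elements put
\[
\nu_I=\frac12\Big(\sum_{j\in I}\nu_j-\sum_{j\notin I}\nu_j\Big),\qquad
\Pi=(2w-1)\prod_I(w-\nu_I-1).
\]
The polynomial $\Pi$ is invariant under $\sigma\mapsto\sigma^*$. Among its factors are $\gamma-1$ and the nine forms $\alpha'_i+\beta'_j-1$.

\begin{Prop}\label{P:cont}
The function $\Pi Z_\tau$ continues holomorphically to $\Omega$, with polynomial growth. For $3/7\le w<1/2$ we have
\begin{equation}\label{E:twist}
(\Pi Z_\tau)(0,w)\prec N^{3/2-2w+O(\eta)} .
\end{equation}
\end{Prop}

We shall use Bochner's theorem \cite[Theorem 2.5.10]{Ho}: a holomorphic function on a tube with connected open base extends to the tube over the convex hull. The extension of $f$ omits every value $c$ omitted by $f$, since $1/(f-c)$ extends too. So bounds for $|f|$ persist. Applying this to $f/((s+20)(w+20))^A$ over relatively compact connected open subsets of the base, we see that an estimate $f\prec Y$ with constant $Y$ persists as well.

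We first treat the two parts of the dual series $Z'$.

\begin{Lem}\label{L:dual}
The function $(2w-1)Z'_{>1}$ continues holomorphically to
\[
\Omega_3=\{\gamma'>1,\ w>0,\ w+s>1,\ s''<\hf+\eta\}\supset\Omega_2,
\]
and is $\prec N^{\gamma'/2+O(\eta)}$ there. For $3/2<s<3/2+2\eta$,
\begin{equation}\label{E:res}
\Res_{w=1/2}Z'_{>1}=\frac12f''_\infty(1)\prod_p\Delta(\bd'_p,\sigma'').
\end{equation}
\end{Lem}

\begin{proof}
On the part $w>1/2$ of $\Omega_3$ we have $\gamma'>1$ and $\gamma''>1$. The series converges there by Lemma~\ref{L:conv}. If $s'\ge0$ we apply that lemma to $\sigma'$, and if $s'\le0$ we first use \eqref{E:FE} and apply it to $\sigma''$.

On the part $s''>1/2$, formula \eqref{E:FE} and Lemma~\ref{L:open} give $Z'_{>1}=D''+\cO''-Z''_1$, where the right side is formed from $(\sigma'',\bd',H'')$. This holds at first for $w>1/2$. But $\cO''$ and $Z''_1$ converge for all $w>0$, and
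\[
D''=f''_\infty(1)\,\zeta(2w)\prod_p\Delta(\bd'_p,\sigma''),
\]
where the product converges for $w>0$. This continues $(2w-1)Z'_{>1}$ to the second part and proves \eqref{E:res}.

By \eqref{E:norm}, the holomorphic function $N^{-\gamma'/2}(2w-1)Z'_{>1}$ is $\prec N^{O(\eta)}$ on both parts. The two parts meet, and their corners $(\hf,\hf)$ and $(1,0)$ lie on the line $w+s=1$. So their convex hull is $\Omega_3$, and Bochner's theorem applies.
\end{proof}

\begin{Lem}\label{L:zeta}
The function $\prod_{i,j}(\alpha'_i+\beta'_j-1)\cdot Z'_1$ continues holomorphically from $s'>1/2$ to $\Omega_2$, with polynomial growth. For $s'<1/2$ the continuation of $Z'_1$ has the form $E_0+E_1$, where:
\begin{enumerate}
\item $E_0\prec N^{\gamma'/2+O(\eta)}$;
\item $E_1$ is holomorphic, with polynomial growth, in the larger region
\[
\{-\tfrac14<s'<\hf,\ \gamma'>0,\ w>0\},
\]
and $E_1\prec N^{1-w+O(\eta)}$ for $\Re s=1/4$, $3/7\le w\le1/2$.
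\end{enumerate}
\end{Lem}

\begin{proof}
We have $Z'_1=\int_\RR W(t)\,dt$, where
\[
W(t)=H'_0(t)\,\cL_{\sigma'}(t,1)\prod_pR'_p(p^{-it}).
\]
Let $\delta'=\min(\gamma',2w)>0$. By Proposition~\ref{P:basic}(2), the product over $p\notin S$ converges and is bounded for $|\Im t|\le\hf+|s'|+\delta'/4$. Together with Lemma~\ref{L:real}, this shows that $W$ is meromorphic in an open strip containing $|\Im t|\le|\hf-s'|$. Its only possible poles are
\[
t_j=i(\alpha'_j-\hf),\qquad\tilde t_j=-i(\beta'_j-\hf)\qquad(j=1,2,3).
\]
For $1/2<s'<1/2+\eta$, moving the contour gives
\[
Z'_1=\int_{\Im t=\eta}W(t)\,dt+2\pi i\,\Sigma,
\]
where $\Sigma$ is the sum of the residues at the points $t_j$. The integral is holomorphic, with polynomial growth, for $|s'-\hf|<\eta$, $\gamma'>1$.

Write $W=W_0/(P_1P_2)$, with $P_1=\prod_j(t-t_j)$ and $P_2=\prod_j(t-\tilde t_j)$. The resultant $\mathcal R$ of $P_1$ and $P_2$ is a nonzero constant multiple of $\prod_{i,j}(\alpha'_i+\beta'_j-1)$. There is a polynomial $B$ in $t$ and the parameters such that $BP_2\equiv\mathcal R\pmod{P_1}$. Hence $\mathcal R\Sigma$ is the divided difference of $BW_0$ at $t_1,t_2,t_3$. It is holomorphic in the parameters, whether or not the $t_j$ coincide. These points lie on a horizontal segment of bounded length, and the divided difference is $\ll\sup|BW_0|$ over a fixed small neighbourhood of that segment. The same applies to the sum $\widetilde\Sigma$ of the residues at the $\tilde t_j$.

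This gives the continuation across $s'=1/2$. For $s'<1/2$, moving the contour back gives $E_0+E_1$ with
\[
E_0=\int_\RR W(t)\,dt,\qquad E_1=2\pi i(\Sigma-\widetilde\Sigma).
\]
For $s'\ge0$ we estimate $E_0$ by Lemma~\ref{L:conv} and \eqref{E:norm}. For $s'\le0$ we first apply \eqref{E:FE}, noting that $\gamma''>1/2$ on $\Omega_2$. This proves (1).

The first part of (2) follows from the description of $\Sigma$ and $\widetilde\Sigma$, since $\mathcal R^{-1}\prec1$ for $s'<1/2$. Finally, let $\Re s=1/4$ and $3/7\le w\le1/2$, so that $s'\ge5/56$. Near the poles we have $|\Im t|\le\theta$, where $\theta=\hf-s'+\eta<\hf+s'$. Lemma~\ref{L:elem} then gives
\[
R'_p(p^{-it})\ll p^{m(\bd_p)(\gamma'/2+\theta)+O(\eta)}\qquad(p\in S).
\]
Since $\gamma'/2+\theta=1-w+\eta$, the bound for $E_1$ follows.
\end{proof}

\subsection{Proof of Proposition~\ref{P:cont}}
By \eqref{E:xi} and Proposition~\ref{P:basic}(1), each term of $Z_\tau$ is holomorphic on $\Omega_0$ and invariant under $\sigma\mapsto\sigma^*$. We may therefore estimate it assuming $s\ge0$. Lemma~\ref{L:conv}, together with \eqref{E:xi} for the term $q=1$, shows that $Z_\tau$ is holomorphic on $\Omega_0$ and
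\begin{equation}\label{E:trivial}
Z_\tau\prec N^{O(\eta)}\qquad\text{on }\Omega_0 .
\end{equation}

On $\Omega_0\cap\Omega_1$ we have $Z_\tau=D+\cO$. By \eqref{E:Delta}, the function $(\gamma-1)D$ is holomorphic, with polynomial growth, for $s>0$, $w>0$. On $\Omega_1$ we have $s>1/2$ and $s'>1/2$. We define $\cO$ there by the same series, with the basic functions of \ref{SS:second} at the primes outside $S$.

For $\gamma\ge0$ this series converges by Lemma~\ref{L:open}. For $\gamma\le0$ we use \eqref{E:switch}, its counterpart in \ref{SS:second}, and the product formula for $x$ and $1-x$. They give
\[
f_\infty(x)\prod_pf_p(x)=f'_\infty(x)\prod_pf_{\bd'_p,\sigma'}(x).
\]
So $\cO$ coincides term by term with the corresponding series for $\sigma'$, which converges by Lemmas~\ref{L:open} and \ref{L:real}(3). Thus $(\gamma-1)Z_\tau$ continues to $\Omega_1$.

On $\Omega_1\cap\Omega_2$ we have $s'>1/2$ and $\gamma'>1$, so Lemma~\ref{L:open} applies to $Z'$. Its diagonal term vanishes because $f'_\infty(1)=0$. We obtain the reciprocity formula
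\begin{equation}\label{E:recip}
Z_\tau=D+Z' .
\end{equation}
By Lemmas~\ref{L:dual} and \ref{L:zeta}, it continues $\Pi Z_\tau$ to $\Omega_2$.

The symmetry $\sigma\mapsto\sigma^*$ continues $\Pi Z_\tau$ to $\Omega_1^*$ and $\Omega_2^*$. In the chain $\Omega_2^*,\Omega_1^*,\Omega_0,\Omega_1,\Omega_2$ two regions meet exactly when they are neighbours, and the intersections are convex. So we have one holomorphic function of polynomial growth on their union, and Bochner's theorem extends it to $\Omega$.

It remains to prove \eqref{E:twist}. Put $s_0=1-\Re w+\eta$. Then $(s_0,w)\in\Omega_2$, and
\[
(\Pi Z_\tau)(0,w)=\frac1{2\pi i}\Big(\int_{(s_0)}-\int_{(-s_0)}\Big)(\Pi Z_\tau)(s,w)\,e^{s^2}\frac{ds}s .
\]
By symmetry it suffices to estimate the first integral. On its line,
\[
Z_\tau=(D+Z'_{>1}+E_0)+E_1 .
\]
By Lemmas~\ref{L:elem}, \ref{L:dual} and \ref{L:zeta}, the bracket is
\[
\prec N^{\gamma'/2+O(\eta)}=N^{3/2-2w+O(\eta)}.
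\]
In the integral of $E_1$ we move the line to $\Re s=1/4$, which Lemma~\ref{L:zeta}(2) permits. That integral is then $\prec N^{1-w+O(\eta)}$, and $1-w\le3/2-2w$. \qed

\section{Sieving and the residue: proof of the main theorem}\label{S:proof}

\subsection{The sieve}
Let $s=0$. Denote by $\cZ_\mu(w)$ the series $Z$ formed with the datum $(1,1)$ at every prime. It converges absolutely for $w>1$, as in Lemma~\ref{L:conv}. In particular,
\[
\cZ_0(w)=\sum_q\frac{q^{-w}}{\varphi(q)}\sideset{}{^\kappa}\sum_{\chi\bmod q}
\int_\RR|L(\hf+it,\chi)|^6h(t)\,dt .
\]

By Proposition~\ref{P:basic}(2), there is an absolute $p_0$ such that $|F^\bb_p-1|\le1/2$ for $p>p_0$ and $w\ge1/4$. For such $p$ write $1-R^\bb_p/F^\bb_p=\sum_ka_{p,k}z^k$. Then
\begin{equation}\label{E:decomp}
(1,1)=\frac{\bb_p(\sigma)}{F_p^\bb}+\sum_{|k|\le3}a_{p,k}\cdot(z^k,0),\qquad
a_{p,k}\ll p^{-1-w-m(z^k,0)/2}.
\end{equation}
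This is where the weight $q/\varphi(q)$ matters. The weight $1$ corresponds to the datum $(1,1-1/p)$, for which $a_{p,0}$ would be of size $1/p$.

Consider the twists $\tau$ which have the datum $(1,1)$ at every $p\le p_0$, and data $(z^{k_p},0)$ at the other primes of $S$. For these put
\[
c_\tau(w)=\prod_{p\notin S}(F^\bb_p)^{-1}\prod_{p\in S,\ p>p_0}a_{p,k_p}.
\]
These functions are holomorphic for $w>1/4$, and the first product is bounded. Each term of $Z$ is linear in each datum, and $\sum_{p,k}|a_{p,k}|<\infty$. Hence
\begin{equation}\label{E:sieve}
\cZ_\mu(w)=\sum_\tau c_\tau(w)Z_\tau(0,w)\qquad(w>1).
\end{equation}

\begin{Prop}\label{P:sieve}
After multiplication by $\Pi(0,w)$, the series \eqref{E:sieve} converges locally uniformly for $3/7<w\le2$. Thus $\Pi(0,w)\cZ_\mu(w)$ is holomorphic for $w>3/7$, and has polynomial growth uniformly in $\mu$.
\end{Prop}

\begin{proof}
Let $3/7<w_0<1/2$. On the line $\Re w=w_0$, the estimates \eqref{E:twist} and \eqref{E:decomp} give
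\[
\sum_\tau|c_\tau\Pi Z_\tau|\prec\prod_{p>p_0}\Big(1+O\Big(\sum_{m=1}^3p^{-1-w_0+m(1-2w_0)+O(\eta)}\Big)\Big).
\]
Since $3(1-2w_0)<w_0$, the product converges if $\eta$ is small enough. On $\Re w=2$ we use \eqref{E:trivial} instead. So, after division by a fixed power of $w+1$, the series converges uniformly on both lines. The Phragm\'en--Lindel\"of principle, applied to differences of partial sums, gives uniform convergence between them.
\end{proof}

\subsection{}\label{SS:Mellin}
For the rest of this section $\mu=0$, so that $\Pi(0,w)=(2w-1)(w-1)^{20}$. By Mellin inversion,
\[
M(Q)=\frac1{2\pi i}\int_{(2)}\cZ_0(w)\widetilde\Psi(w+1)Q^{w+1}dw .
\]
Move the line to $\Re w=3/7+\eps$. The residue at $w=1$ is $Q^2P(\log Q)$ for a polynomial $P$, which we identify in Section~\ref{S:CFKRS}. The pole at $w=1/2$ is at most simple. This gives the formula of Theorem~\ref{T:main} with $C=\Res_{w=1/2}\cZ_0(w)$. We now compute this number.

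\subsection{The residue}
We restrict to the complex line $w=1/2$. For $1/2<s<1$ it lies in $\Omega_2$, and $D$ and $Z'_1$ are regular along it. By \eqref{E:recip}, the functions $Z_\tau$ and $Z'_{>1}$ have the same residue there. By \eqref{E:res} and \eqref{E:Cauchy}, for $3/2<s<3/2+2\eta$ the residue of $Z'_{>1}$ is
\begin{equation}\label{E:ress}
\frac12f''_\infty(1)\,\zeta(\hf+s)^9\zeta(\hf+3s)\prod_{p\in S}
\frac{\Delta(\bd'_p,\sigma'')}{\zeta_p(\hf+s)^9\zeta_p(\hf+3s)} .
\end{equation}
By Lemmas~\ref{L:switch} and \ref{L:real}, this expression is meromorphic for $-1/6<s<2$. The residue of $Z'_{>1}$ is holomorphic for $1/2<s<3/2+2\eta$, and that of $Z_\tau$ is meromorphic for $-1<s<1$. By the identity theorem, \eqref{E:ress} is also the residue of $Z_\tau$ at $s=0$.

Now take $s=0$ and $\gamma=w=1/2$. Consider the linear form on data
\[
\Lambda_p(\bd)=(1-r)^{10}\Delta(\bd',\sigma'').
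\]
By \eqref{E:selfdual}, Proposition~\ref{P:basic}(1) and \eqref{E:Cauchy}, we have $\Lambda_p(\bb_p(\sigma))=1$. By the formulas of Lemma~\ref{L:switch}, $\Lambda_p$ is bounded on elementary data uniformly in $p$. Summing the residues in \eqref{E:sieve} and using \eqref{E:decomp}, we get
\begin{equation}\label{E:C}
C=\frac12f''_\infty(1)\,\zeta(\hf)^{10}\prod_p\Lambda_p(1,1).
\end{equation}

\subsection{The finite places}
Here $v=r$ and $u_j=\tu_j=1$. Write $j=(1-r^2)|k|$. For the datum $(1,1)$ we have
\[
c(k)=r^{|k|}\,\frac{1+4r^2+r^4+\frac32(1+r^2)j+\frac12j^2}{(1-r^2)^5},\qquad
F'=c(0)+r+r^2-\frac{r^5}{1-r^2}.
\]
On the unit circle,
\[
\frac{L_{\sigma''}(z)}{L_{\sigma'}(z)}=\left|\frac{1-r^{3/2}z}{1-r^{1/2}z}\right|^6
=\Big(r+(1-r^2)\sum_kr^{|k|/2}z^k\Big)^3=\sum_kA_kz^k,
\]
where
\[
A_k=r^3\mathbf 1_{k=0}+r^{|k|/2}(1-r^2)\Big(1+9r+19r^2+9r^3+r^4+\tfrac32(1+4r+r^2)j+\tfrac12j^2\Big).
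\]
We substitute \eqref{E:Rprime} in the definition of $\Delta(\bd',\sigma'')$, with $v''=r^2$, and obtain
\[
\Delta(\bd',\sigma'')=(1-r^2)\sum_kc(k)r^{|k|/2}A_k+(rF'-r^3)A_0+F'(r^2-r^4-r^6).
\]
All three terms are positive, because $r^2\le1/2$ and $F'>1$. Summing the geometric series and their derivatives gives
\begin{multline*}
\Delta(\bd',\sigma'')=\frac{1+6r+20r^2+30r^3+20r^4+6r^5+r^6}{(1-r)^4}\\
+r^2(1+10r+19r^2-20r^4-20r^5-21r^6-10r^7-r^8).
\end{multline*}
Thus $\Lambda_p(1,1)=\mathcal C(r)>0$, with $\mathcal C$ as in \eqref{E:Cr}.

\subsection{The real place}
At our point $H_\kappa=h$ and $s'=1/4$, so $H''_e=H'_e\,b_e^3$. The beta integral gives
\[
\int_{\RR^\times}|x|^{1/4+iy}|1-x|^{-1/2}\sgn(x)^e\frac{dx}{|x|}=b_e(y).
\]
By Fubini's theorem, $H'_e(y)=\frac1{4\pi}\int_\RR h(t)b_{e+\kappa}(y-t)\,dt$. Therefore
\[
f''_\infty(1)=\frac12\sum_e\int_\RR H''_e(y)\,dy=\frac1{8\pi}\int_\RR h(t)J_\kappa(t)\,dt .
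\]
Together with \eqref{E:C}, this gives the value of $C$ stated in Theorem~\ref{T:main}.

\section{Relation to the moment conjecture and to $E_6$}\label{S:CFKRS}

\subsection{The twenty main terms}
It remains to identify $P$. As in \cite{BC}, we compute one residue and obtain the others by symmetry. At $s=0$ we have $\nu=\mu$, and we write $\mu_I$ for $\nu_I$. The product of the six functions $\xi$ in \eqref{E:xi} is then
\[
\epsilon_\chi^{-3}\prod_{j=1}^6\xi(\hf+\mu_j+it,\chi).
\]
So $\cZ_\mu(w)$ is symmetric in $\mu_1,\dots,\mu_6$. Suppose that the six numbers $\mu_j$ are distinct, and that the twenty numbers $\mu_I$ are distinct. Then the poles of $\cZ_\mu$ at $w=1+\mu_I$ are at most simple.

Let $I_0=\{1,2,3\}$. On $\Omega_1$ the residue of $Z_\tau$ along $\gamma=1$ is that of $D$, namely $f_\infty(1)\prod_p\Delta(\bd_p,\sigma)$. Formula \eqref{E:Cauchy} continues this expression along the line $\gamma=1$ to $s=0$, and the path stays in $\Omega$ by convexity. We sum over $\tau$ as in \eqref{E:C}. The residue of $\cZ_\mu$ at $w=1+\mu_{I_0}$ turns out to be
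\[
\mathfrak m_{I_0}=\frac12\int_\RR H_\kappa(t)\,dt\ \prod_{i\le3<j}\zeta(1+\mu_i-\mu_j)
\prod_p\frac{(1-p^{-1})B_p+p^{-1}-p^{-2}-p^{-3}}{\prod_{i\le3<j}\zeta_p(1+\mu_i-\mu_j)},
\]
where $B_p$ is the constant term of $L_\sigma(z)$. The other residues $\mathfrak m_I$ are obtained by permuting the $\mu_j$. The twenty poles thus contribute
\begin{equation}\label{E:twenty}
\sum_I\mathfrak m_I\,\widetilde\Psi(2+\mu_I)\,Q^{2+\mu_I}
\end{equation}
to the shifted version of the integral in \ref{SS:Mellin}.

Let us compare this with \cite{CFKRS}, in the form of Conjecture 2 of \cite{CIS}. Let $\varphi^*(q)$ be the number of primitive characters modulo $q$; those of parity $\kappa$ number $\hf\varphi^*(q)+O(1)$. The term of the conjecture indexed by $I_0$ is that number times
\[
q^{\mu_{I_0}}\int_\RR H_\kappa(t)\,dt\ \prod_{p\nmid q}B_p,
\]
where the product is regularized by the nine zeta functions above. We have
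\[
(1-p^{-1})\Big(B_p+\sum_{n\ge1}\frac{\varphi^*(p^n)}{p^n\varphi(p^n)}\Big)
=(1-p^{-1})B_p+p^{-1}-p^{-2}-p^{-3}.
\]
Hence the sum of this term against $\Psi(q/Q)\,q/\varphi(q)$ has main term $\mathfrak m_{I_0}\widetilde\Psi(2+\mu_{I_0})Q^{2+\mu_{I_0}}$. So \eqref{E:twenty} is the predicted main term.

Finally, let $\mu\to0$ along a generic ray. The functions $\Pi(0,w)\cZ_\mu(w)$ converge for $w>1$, and by Proposition~\ref{P:sieve} they are locally uniformly bounded for $w>3/7$. By Vitali's theorem they converge uniformly on a small circle about $w=1$. Hence \eqref{E:twenty} tends to $Q^2P(\log Q)$. Along the ray each $\mathfrak m_I$ has a pole of order at most $9$ at the origin, so $\deg P\le9$. This completes the proof of Theorem~\ref{T:main}. \qed

\subsection{The root system}
The linear forms
\[
\nu_i-\nu_j\quad(i\ne j),\qquad\pm(w-\nu_I),\qquad\pm2w
\]
are the $30+40+2$ roots of a root system of type $E_6$. As simple roots one may take $\nu_1-\nu_2,\dots,\nu_5-\nu_6$ and $\gamma$, the last being joined to $\nu_3-\nu_4$. The functional equations of the $L$-functions give the subgroup $S_6$ of the Weyl group. The involution $\sigma\mapsto\sigma'$ of the reciprocity formula \eqref{E:recip} is the reflection in $\gamma$.

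The zero set of $\Pi$ consists of the $21$ hyperplanes on which a positive root involving $\gamma$ takes the value $1$. Twenty of these roots contain $\gamma$ once, and they give the twenty terms of the moment conjecture. The remaining one is the highest root $2w$. It contains $\gamma$ twice, and it gives the term $Q^{3/2}$.

\begin{thebibliography}{CFKRS}

\bibitem[BC]{BC} S.~Baluyot, M.~\v Cech, {\em Multiple Dirichlet series predictions for moments of $L$-functions: unitary, symplectic and orthogonal examples}, arXiv:2501.12529.

\bibitem[BG]{BG} D.~Bump, A.~Gamburd, {\em On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. {\bf 265} (2006), 227--274.

\bibitem[CLMR]{CLMR} V.~Chandee, X.~Li, K.~Matom\"aki, M.~Radziwi\l\l, {\em The sixth moment of Dirichlet $L$-functions at the central point}, arXiv:2409.01457.

\bibitem[CFKRS]{CFKRS} J.~B.~Conrey, D.~W.~Farmer, J.~P.~Keating, M.~O.~Rubinstein, N.~C.~Snaith, {\em Integral moments of $L$-functions}, Proc. London Math. Soc. {\bf 91} (2005), 33--104.

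\bibitem[CIS]{CIS} J.~B.~Conrey, H.~Iwaniec, K.~Soundararajan, {\em The sixth power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. {\bf 22} (2012), 1257--1288; arXiv:0710.5176.

\bibitem[D]{D} A.~Diaconu, {\em On the third moment of $L(\frac12,\chi_d)$ I: the rational function field case}, arXiv:1801.00486.

\bibitem[DGH]{DGH} A.~Diaconu, D.~Goldfeld, J.~Hoffstein, {\em Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. {\bf 139} (2003), 297--360.

\bibitem[DW]{DW} A.~Diaconu, I.~Whitehead, {\em On the third moment of $L(\frac12,\chi_d)$ II: the number field case}, arXiv:1804.00690.

\bibitem[G]{G} P.~X.~Gallagher, {\em A large sieve density estimate near $\sigma=1$}, Invent. Math. {\bf 11} (1970), 329--339.

\bibitem[H\"o]{Ho} L.~H\"ormander, {\em An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[Hu]{Hu} M.~N.~Huxley, {\em The large sieve inequality for algebraic number fields. II. Means of moments of Hecke zeta-functions}, Proc. London Math. Soc. {\bf 21} (1970), 108--128.

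\end{thebibliography}
\end{document}
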